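\documentclass[a4paper,12pt,reqno]{article}

\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\def\Z{\mathbb{Z}}
\def\P{\mathbb{P}}
\def\PP{\mathbf{P}}
\def\EE{\mathbf{E}}
\def\one{\mathbf{1}}
\def\cL{\mathcal{L}}
\DeclareMathOperator{\dist}{dist}

\title{The contact process in inhomogeneous media:\\ sparse refuges and the optimal moment\\ exponent for extinction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the contact process on $\Z^d$ with death and infection rates that vary in space. We prove that a subcritical process still dies out after its rates are modified, provided that the logarithm of the modification has small density along lattice animals. In particular, lowering the death rate on a set of zero density in this sense never changes the critical value. For independent random rates, Klein's extinction theorem requires logarithmic moments of order larger than $4d^2$, while Andjel showed that no order smaller than $d$ is enough. We close this gap by proving that every order larger than $d$ suffices. The proofs rest on an explicit supersolution and use no multiscale analysis.
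\end{abstract}

\section{Setting and main results}

This paper concerns the survival of a population in a hostile territory that contains some refuges, that is, places where mortality is low or reproduction is high. When individuals are discrete and space is limited, a bounded refuge cannot keep a population alive for ever. It can however do so for a time that is exponentially long in its size, and meanwhile the population has many chances to reach another refuge.

The standard model for this situation is the contact process \cite{harris}. Its behaviour with constant rates is well understood. With variable rates, the interplay between long lifetimes and unlikely crossings takes place on all scales at once, and in dimension $d\geq2$ it has been controlled by multiscale arguments that need assumptions much stronger than the expected ones.

Here, we give a direct bound on the probability that the population travels from one site to another. It allows us to address two questions from the early 1990s. How thin must the set of refuges be in order to leave the critical value unchanged? And, if the rates are random, how heavy can their tails be before extinction becomes impossible?

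\subsection{The model}

Let $d\geq1$. We denote by $|x|$ the $\ell^1$ norm on $\Z^d$, by $\dist$ the associated distance, and we write $x\sim y$ if $|x-y|=1$. An \emph{environment} is a family of death rates $\delta_y\in(0,\infty)$ and of infection rates $\lambda_{yx}\in[0,\infty)$, for $y\in\Z^d$ and $x\sim y$. An occupied site $y$ becomes empty at rate $\delta_y$ and occupies its neighbour $x$ at rate $\lambda_{yx}$. We set
\begin{equation}\label{eq:r}
r_y:=\frac{1}{\delta_y}\sum_{x\sim y}\lambda_{yx}.
\end{equation}

We use the graphical construction, whose law is denoted by $\P$. Independent Poisson processes place death marks on $\{y\}\times[0,\infty)$ at rate $\delta_y$, and arrows from $y$ to $x$ at rate $\lambda_{yx}$. An \emph{open path} moves forward in time, avoids the death marks and follows finitely many arrows. For $V\subset\Z^d$, we write ``$o\to z$ in $V$'' if some open path starting from $(o,0)$ reaches the site $z$ and uses only sites of $V$.

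\begin{definition}
We say that \emph{extinction} occurs if, for every $o\in\Z^d$, the set of space-time points reached by open paths from $(o,0)$ is almost surely bounded. Otherwise, we say that \emph{survival} occurs.
\end{definition}

The \emph{homogeneous} process has $\delta_y=1$ and $\lambda_{yx}=\lambda$ for all $x\sim y$. We call $\P_\lambda$ its law and $\lambda_c\in(0,\infty)$ its critical value.

We also consider \emph{independent environments}. In these, the $\delta_y$ are independent and identically distributed, and they are independent of the infection rates. The latter are independent and identically distributed, either over oriented edges, or over unoriented edges with $\lambda_{yx}=\lambda_{xy}$. We use $\PP$ and $\EE$ for the law of the environment, and we put
\[
R:=\lambda_{0e_1}/\delta_0 .
\]

\subsection{State of the art}

For the homogeneous process we refer to \cite{liggettbook}. We need the following result of Bezuidenhout and Grimmett.

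\begin{theorem}[\cite{bg}]\label{thm:bg}
For every $\lambda<\lambda_c$ there exist $C_0\geq1$ and $\alpha>0$ such that, for all $n\geq0$,
\[
\P_\lambda\big(0\to z \text{ in }\Z^d\text{ for some $z$ with }|z|\geq n\big)\leq C_0e^{-\alpha n}.
\]
\end{theorem}

Deterministic inhomogeneities were studied by Madras, Schinazi and Schonmann \cite{mss}. They lowered the death rate to a fixed value on a set of sites, and proved that the critical value does not move if this set is sufficiently sparse. They also showed that an inhomogeneous process may survive at its critical point. Jung \cite{jung} proved that adding or removing finitely many edges of a transitive graph preserves the critical value, and Newman and Wu \cite{nw} considered defects placed on a subspace. One would like a condition that involves only the density of the refuges. For $d\geq2$ the usual notion of density is not suitable, since a single line of good refuges already lowers the critical value.

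\medskip

Random environments were considered by Bramson, Durrett and Schonmann \cite{bds} and by Liggett \cite{liggett91}. For $d=1$, Liggett proved extinction under a condition on the first moment of the logarithms of the rates. In the opposite direction, Newman and Volchan \cite{nv} proved survival on $\Z$ for every constant infection rate $\lambda>0$ when the death rates are bounded and $t\,\PP(\log(1/\delta_0)>t)\to\infty$.

In higher dimension, the main result is due to Klein, who developed the multiscale analysis of \cite{ck}; see also \cite{akn}.

\begin{theorem}[\cite{klein}]\label{thm:klein}
Consider an independent environment with symmetric infection rates. Assume that $\log(1+\lambda_{0e_1})$ and $\log(1+1/\delta_0)$ have a finite moment of order $\beta$, where
\[
\beta>2d^2\Big(1+\sqrt{1+\tfrac1d}+\tfrac1{2d}\Big).
\]
If $\EE[\log^\beta(1+R)]$ is sufficiently small, then extinction occurs almost surely.
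\end{theorem}

Andjel \cite{andjel} showed that, for $d\geq2$ and $\beta<d$, survival is possible with $\EE[\log^\beta(1+R)]$ arbitrarily small. In the plane, for instance, this leaves all the exponents between $2$ and about $19.8$ undecided. To our knowledge, the gap has remained open since. Another hierarchical method, cumulative merging, was introduced by M\'enard and Singh \cite{ms} to prove extinction on some graphs with unbounded degrees.

\subsection{Main results}

We call \emph{animal} a finite connected subset of $\Z^d$. Given $w:\Z^d\to[0,\infty)$, we write $w(T):=\sum_{y\in T}w_y$ and define
\begin{equation}\label{eq:rho}
\begin{split}
W_w(n)&:=\max\{w(T)\ :\ T\text{ is an animal},\ 0\in T,\ \#T\leq n\},\\
\rho(w)&:=\liminf_{n\to\infty}\frac{W_w(n)}{n}.
\end{split}
\end{equation}
The quantity $W_w(n)$ is the weight of the greedy lattice animal of \cite{cggk}. We call $\rho(w)$ the \emph{linear density} of $w$.

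\subsubsection{The case of a deterministic environment}

Our first result holds in the whole subcritical phase and allows unbounded rates.

\begin{theorem}\label{thm:main}
Let $0<\lambda<\lambda_c$. There exists $\varepsilon=\varepsilon(d,\lambda)>0$ with the following property. If $w:\Z^d\to[0,\infty)$ satisfies $\rho(w)<\varepsilon$ and
\begin{equation}\label{hyp:w}
\delta_y\geq e^{-w_y},\qquad \lambda_{yx}\leq\lambda e^{w_y}\qquad\text{for all }x\sim y,
\end{equation}
then extinction occurs.
\end{theorem}

Consider now the model of \cite{mss}. The infection rates are all equal to $\lambda$, and the death rate is $\delta\in(0,1)$ on a set $F\subset\Z^d$ and $1$ elsewhere. Call $\lambda_c(F,\delta)$ the critical value of $\lambda$. By monotonicity $\lambda_c(F,\delta)\leq\lambda_c$, and Theorem \ref{thm:main} with $w=\log(1/\delta)\one_F$ gives the reverse inequality for thin sets.

\begin{corollary}\label{cor:mss}
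If $\rho(\one_F)=0$, then $\lambda_c(F,\delta)=\lambda_c$ for every $\delta\in(0,1)$.
\end{corollary}

The hypothesis holds if $\dist(y,F\setminus\{y\})\to\infty$ as $|y|\to\infty$ in $F$, however slowly. It also holds if
\[
\liminf_{n\to\infty}\frac{\#(F\cap[-n,n]^d)}{n}=0,
\]
so that $F$ may contain arbitrarily large cubes. For $d=1$, this last condition is equivalent to $\rho(\one_F)=0$.

Zero cannot be replaced by any positive number in Corollary \ref{cor:mss}. Indeed, the set $F=L\Z e_1$ has linear density $1/L$, and Proposition \ref{prop:surv} below gives survival when $\log(1/\delta)\geq C_*L$, with $C_*$ depending only on $d$ and $\lambda$. The same example shows that Theorem \ref{thm:main} is sharp up to the value of $\varepsilon$. We do not prove that the condition $\rho(\one_F)=0$ is necessary for every set $F$.

\subsubsection{The case of a random environment}

The next theorem closes the gap between the results of Klein and Andjel.

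\begin{theorem}\label{thm:random}
Consider an independent environment on $\Z^d$, $d\geq1$. Then:
\begin{enumerate}
\item for every $\beta>d$ there exists $\varepsilon=\varepsilon(d,\beta)>0$ such that, if
\[
\EE[\log^\beta(1+R)]<\varepsilon,
\]
then extinction occurs $\PP$-almost surely;
\item if
\begin{equation}\label{hyp:int}
\int_0^\infty\PP(\log R>t)^{1/d}\,dt<\infty,
\end{equation}
then there exists a deterministic $a>0$ such that, $\PP$-almost surely, extinction occurs for the process with infection rates $a\lambda_{yx}$.
\end{enumerate}
\end{theorem}

Thus the critical moment exponent is exactly $d$. Moreover, only the ratio $R$ matters, and the separate moment conditions of Theorem \ref{thm:klein} are not needed. We do not decide the endpoint $\beta=d$ for $d\geq2$. Klein's theorem also covers the unoriented version of the model, to which our argument does not apply.

\paragraph{Effects of rare and strong refuges.}
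We also obtain the exact order of strength that rare refuges need in order to save a subcritical population.

\begin{theorem}\label{thm:dilute}
Let $d\geq2$ and $0<\lambda<\lambda_c$. Assume that all infection rates equal $\lambda$, and that the death rates are independent, equal to $\delta\in(0,1)$ with probability $p\in(0,1]$ and to $1$ otherwise. There exist $0<c<C$, depending only on $d$ and $\lambda$, such that $\PP$-almost surely:
\begin{enumerate}
\item if $p^{1/d}\log(1/\delta)\leq c$, then extinction occurs;
\item if $p^{1/d}\log(1/\delta)\geq C$, then survival occurs.
\end{enumerate}
\end{theorem}

The second part is a block construction in the spirit of \cite{andjel,akn}, included for completeness. It recovers the optimality of the exponent. Indeed, for $\delta=\exp(-Cp^{-1/d})$ and $\beta<d$ we have
\[
\EE[\log^\beta(1+R)]\leq\lambda^\beta+p\big(\lambda+Cp^{-1/d}\big)^\beta\longrightarrow\lambda^\beta\qquad\text{as }p\to0,
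\]
and $\lambda$ can be taken as small as we wish.

\subsection{Organisation of the paper}

Section \ref{s:animals} collects the properties of the linear density that we use. In Section \ref{s:hitting} we construct the supersolution and derive two bounds on hitting probabilities. Section \ref{s:ltb} deals with the large time behaviour and contains the proofs of Theorems \ref{thm:main}, \ref{thm:random} and \ref{thm:dilute}.

\section{Lattice animals and their properties}\label{s:animals}

We will often use the following elementary fact. By the depth-first traversal of a spanning tree, an animal with $n$ sites is the range of a nearest-neighbour walk with $2n-2$ steps, which may start from any of its sites. We call this walk a \emph{tour}. In particular, at most $(2d)^{2n}$ animals with $n$ sites contain the origin.

For $m\geq1$, we set
\[
V_m:=[-m,m]^d\cap\Z^d,\qquad\partial V_m:=V_m\setminus(-m,m)^d .
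\]

\subsection{Deterministic weights}

The definition of $\rho$ controls only a sequence of sizes. The next lemma turns this into a bound for all large animals in suitable boxes.

\begin{lemma}\label{lem:boxes}
Let $w:\Z^d\to[0,\infty)$. Then:
\begin{enumerate}
\item $\rho(w)$ is invariant under translations of $w$;
\item if $\theta>3(d+1)\rho(w)$, there are infinitely many $m$ such that
\begin{equation}\label{eq:goodbox}
w(T)\leq\theta\,\#T\qquad\text{for every animal }T\subset V_m\text{ with }\#T\geq m .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
1. Joining an animal to the origin gives $W_{w(\cdot+o)}(n)\leq W_w(n+|o|)$. Hence $\rho(w(\cdot+o))\leq\rho(w)$, and the reverse inequality follows by symmetry.

2. Let $T\subset V_m$ be an animal with $\#T\geq m$. Cut a tour of $T$ into at most $3\#T/m$ consecutive pieces, each with at most $m$ sites. Each piece is connected, and can be joined to the origin by adding at most $dm$ sites. Therefore
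\[
w(T)\leq3\,\#T\,\frac{W_w((d+1)m)}{m}.
\]
Since $W_w$ is nondecreasing, the lower limit of the last fraction as $m\to\infty$ is $(d+1)\rho(w)$. This gives the claim.
\end{proof}

\subsection{Random weights}

For independent weights, the following bound is due to Martin \cite{martin}, after \cite{cggk}. We give the short proof of the version that we need. A site $y$ is called even or odd according to the parity of $|y|$.

\begin{lemma}\label{lem:martin}
Let $(w_y)_{y\in\Z^d}$ be a nonnegative, stationary and ergodic field. Assume that the weights of the even sites are independent, and so are those of the odd sites. Then there is $c_d$, depending only on $d$, such that almost surely
\[
\rho(w)\leq c_d\int_0^\infty\PP(w_0>t)^{1/d}\,dt .
\]
\end{lemma}

\begin{proof}
Fix $n\geq1$ and $t>0$, and put $s:=\PP(w_0>t)^{1/d}$. Let $N_t$ be the largest number of even sites with $w_y>t$ in an animal that contains $0$ and has at most $n$ sites. We claim that
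\begin{equation}\label{eq:N}
\EE N_t\leq\max\{20,3^d\}\,ns .
\end{equation}
If $s\geq1/6$, this follows from $N_t\leq n$. If $ns\leq1$, it follows from $\EE N_t\leq(2n+1)^ds^d\leq3^dns$.

Suppose then that $s<1/6$ and $ns>1$. If $N_t\geq k$, a tour gives distinct even sites $a_1,\dots,a_k$ of weight larger than $t$, with $\sum_{i=1}^k|a_i-a_{i-1}|\leq2n$, where $a_0=0$. Since $\sum_{j\in\Z}e^{-\sigma|j|}\leq3/\sigma$ for $\sigma\in(0,1]$, we get
\[
\PP(N_t\geq k)\leq s^{dk}e^{12ns}\Big(\sum_{v\in\Z^d}e^{-6s|v|}\Big)^k\leq e^{12ns}\,2^{-k}.
\]
Hence $\EE N_t\leq12ns/\log2+2\leq20ns$, and \eqref{eq:N} is proved.

The same bound holds for the analogous variable $N_t'$ of the odd sites. We have $W_w(n)\leq\int_0^\infty(N_t+N'_t)\,dt$, so Fatou's lemma gives the desired estimate for $\EE\rho(w)$. Finally, $\rho(w)$ is almost surely constant, by ergodicity and Lemma \ref{lem:boxes}.
\end{proof}

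\section{Bounds on the hitting probabilities}\label{s:hitting}

Throughout this section the environment is fixed, $V\subset\Z^d$ is finite, and we consider only paths in $V$. The contact process restricted to $V$ is a Markov chain $(\xi_t)$ on the subsets of $V$. Its generator is $\cL=\sum_{y\in V}\cL_y$, where $\cL_yf(\eta)=0$ if $y\notin\eta$, and otherwise
\begin{equation}\label{eq:gen}
\cL_yf(\eta)=\delta_y\big[f(\eta\setminus\{y\})-f(\eta)\big]+\sum_{x\in V,\,x\sim y}\lambda_{yx}\big[f(\eta\cup\{x\})-f(\eta)\big].
\end{equation}

\subsection{Construction of a supersolution}

The use of combinations of the functions $\one_{\{\eta\cap A\neq\emptyset\}}$ as test functions is classical, see \cite{harris,hl,liggettbook}. Our choice comes from the following observation. A birth from a site $y\notin A$ can raise $\one_{\{\eta\cap A\neq\emptyset\}}$ only when $y$ is the sole occupied site of $A\cup\{y\}$. In that situation, the death of $y$ lowers the function associated with $A\cup\{y\}$. With suitable coefficients the two effects cancel, whatever the size of the rates. To reach the whole subcritical phase, we apply this idea only on a set $S$ of special sites, and we integrate out the rest of the process.

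Fix $S\subset V$. For $\eta\subset V$ and $A\subset S$, let $E(\eta,A)$ be the event that some open path starting from $\eta\times\{0\}$ visits $S$, and that the first site of $S$ that it visits belongs to $A$. A path starting in $S$ visits $S$ at time $0$. Define
\[
u_A(\eta):=\P\big(E(\eta,A)\big).
\]
Then $u_A(\eta)=1$ if $\eta\cap A\neq\emptyset$, and $u_A(\eta)$ does not depend on $\eta\cap(S\setminus A)$. For $y\in S$, we also set
\begin{equation}\label{eq:Kq}
K(y,A):=\sum_{x\in V,\,x\sim y}\lambda_{yx}\,u_A(\{x\}),\qquad q_y:=1-u_{\{y\}}(V\setminus\{y\}).
\end{equation}

Directly from the definition,
\[
E(\eta\cup\eta',A)=E(\eta,A)\cup E(\eta',A),\qquad E(\eta,A\cup A')=E(\eta,A)\cup E(\eta,A').
\]
These events are preserved by adding arrows and removing death marks. By the Harris--FKG inequality (see \cite{liggettbook}), they are positively correlated, and so are their complements. It follows that
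\begin{equation}\label{eq:fkg1}
u_A(\eta\cup\{x\})-u_A(\eta)=\P\big(E(\{x\},A)\setminus E(\eta,A)\big)\leq u_A(\{x\})\big(1-u_A(\eta)\big),
\end{equation}
and, for $y\in S\setminus A$,
\begin{equation}\label{eq:fkg2}
\begin{split}
1-u_{A\cup\{y\}}(\eta\setminus\{y\})&\geq\big(1-u_{\{y\}}(\eta\setminus\{y\})\big)\big(1-u_A(\eta\setminus\{y\})\big)\\
&\geq q_y\big(1-u_A(\eta)\big).
\end{split}
\end{equation}

\begin{proposition}\label{prop:key}
Let $z\in S$. Let $(c_A)$ be nonnegative numbers, indexed by the sets $A$ with $z\in A\subset S$, such that $c_{\{z\}}>0$ and
\begin{equation}\label{eq:balance}
K(y,A)\,c_A\leq q_y\,\delta_y\,c_{A\cup\{y\}}\qquad\text{for all such $A$ and all }y\in S\setminus A.
\end{equation}
Then, for every $o\in S$,
\[
\P(o\to z\text{ in }V)\leq\frac{1}{c_{\{z\}}}\sum_{\{o,z\}\subset A\subset S}c_A .
\]
\end{proposition}

\begin{proof}
We show that the function
\[
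h(\eta):=\sum_{z\in A\subset S}c_A\,u_A(\eta)
\]
satisfies $\cL h\leq0$.

\emph{Step 1: the sites outside $S$.} The operator $\tilde\cL:=\sum_{y\in V\setminus S}\cL_y$ generates the chain in which the sites of $S$ can become occupied, but neither die nor infect. For this chain the set $\{\eta:\eta\cap A\neq\emptyset\}$ is absorbing, and $u_A(\eta)$ is the probability of ever entering it from $\eta$. Hence $\tilde\cL u_A=0$ for every $A$, and $\tilde\cL h=0$.

\emph{Step 2: the sites of $S$.} Let $y\in\eta\cap S$. If $y\in A$, then $u_A=1$ on every set containing $y$, so \eqref{eq:gen} gives
\begin{equation}\label{eq:in}
\cL_yu_A(\eta)=-\delta_y\big(1-u_A(\eta\setminus\{y\})\big).
\end{equation}
If $y\notin A$, the death of $y$ does not change $u_A$, and \eqref{eq:fkg1} gives
\begin{equation}\label{eq:out}
\cL_yu_A(\eta)\leq K(y,A)\big(1-u_A(\eta)\big).
\end{equation}
For $y=z$, only \eqref{eq:in} occurs, so $\cL_zh(\eta)\leq0$. For $y\neq z$, we pair each set $A\not\ni y$ with $A\cup\{y\}$. By \eqref{eq:in}, \eqref{eq:out}, \eqref{eq:fkg2} and \eqref{eq:balance},
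\[
\cL_yh(\eta)\leq\sum_{z\in A\subset S\setminus\{y\}}\Big[K(y,A)\,c_A-q_y\delta_y\,c_{A\cup\{y\}}\Big]\big(1-u_A(\eta)\big)\leq0 .
\]

\emph{Step 3: conclusion.} By the previous steps, $h(\xi_t)$ is a bounded nonnegative supermartingale. We have $h(\eta)\geq c_{\{z\}}$ whenever $z\in\eta$. Moreover, since $o\in S$, the number $u_A(\{o\})$ equals $1$ if $o\in A$ and $0$ otherwise. Starting from $\{o\}$ and stopping when $z$ first becomes occupied, we obtain
\[
c_{\{z\}}\,\P(o\to z\text{ in }V)\leq h(\{o\})=\sum_{\{o,z\}\subset A\subset S}c_A,
\]
which is the desired inequality.
\end{proof}

\subsection{A bound for arbitrary rates}

The first application requires no assumption on the environment. For $d=1$ it involves only intervals, and is close in spirit to the criterion of \cite{liggett91}.

\begin{corollary}\label{cor:animals}
For all $o,z\in V$,
\[
\P(o\to z\text{ in }V)\leq\sum_{\substack{A\text{ animal}\\ \{o,z\}\subset A\subset V}}\ \prod_{y\in A\setminus\{z\}}r_y .
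\]
\end{corollary}

\begin{proof}
Take $S=V$. Then $u_A(\eta)=\one_{\{\eta\cap A\neq\emptyset\}}$ and $q_y=1$. Also, $K(y,A)\leq r_y\delta_y$, and $K(y,A)=0$ unless $y$ has a neighbour in $A$. Let $c_A:=\prod_{y\in A\setminus\{z\}}r_y$ if $A$ is connected, and $c_A:=0$ otherwise.

If the left-hand side of \eqref{eq:balance} is not zero, then $A$ and $A\cup\{y\}$ are both connected, and $\delta_yc_{A\cup\{y\}}=r_y\delta_yc_A$. So \eqref{eq:balance} holds, and we apply Proposition \ref{prop:key}.
\end{proof}

\subsection{A bound in a subcritical background}

We now take $V=V_m$. For a nonempty $A\subset V_m$, let $\ell(A)$ be the smallest number of sites of an animal $T$ with $A\subset T\subset V_m$. Two sites of $V_m$ can be joined by a shortest path inside $V_m$, so
\begin{equation}\label{eq:steiner}
\ell(A\cup\{y\})\leq\ell(A)+\dist(y,A)\qquad\text{for all }y\in V_m .
\end{equation}

\begin{proposition}\label{prop:background}
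Let $0<\lambda<\lambda_c$. There exist $\alpha,C_1>0$, depending only on $d$ and $\lambda$, with the following property. Let $S\subset V_m$ be such that
\begin{equation}\label{hyp:regular}
\delta_y\geq1\quad\text{and}\quad\lambda_{yx}\leq\lambda\qquad\text{for all }y\in V_m\setminus S\text{ and }x\sim y .
\end{equation}
Then, for all $o,z\in S$,
\[
\P(o\to z\text{ in }V_m)\leq e^{\alpha}\sum_{\{o,z\}\subset A\subset S}e^{-\alpha\ell(A)}\prod_{y\in A\setminus\{z\}}(C_1r_y).
\]
\end{proposition}

\begin{proof}
Let $C_0$ and $\alpha$ be as in Theorem \ref{thm:bg}. The events $E(\eta,A)$ depend only on the death marks at sites of $V_m\setminus S$ and on the arrows leaving these sites. By \eqref{hyp:regular} and the monotone coupling, $u_A(\{x\})$ is at most the $\P_\lambda$-probability of reaching $A$ from $x$. Hence $u_A(\{x\})\leq C_0e^{-\alpha\dist(x,A)}$, and
\begin{equation}\label{eq:Kbound}
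K(y,A)\leq C_0e^{\alpha}\,r_y\delta_y\,e^{-\alpha\dist(y,A)} .
\end{equation}

Next, put $\pi(v):=\P_\lambda(v\to0\text{ in }\Z^d)$. The Harris--FKG inequality and the same coupling give
\[
q_y\geq\prod_{x\in V_m\setminus\{y\}}\big(1-u_{\{y\}}(\{x\})\big)\geq\prod_{v\in\Z^d\setminus\{0\}}\big(1-\pi(v)\big)=:q .
\]
We have $\pi(v)<1$ for $v\neq0$, because the initial particle may die before giving birth. Moreover, $\pi$ is summable by Theorem \ref{thm:bg}. Therefore $q>0$.

Set $C_1:=C_0e^\alpha/q$ and
\[
c_A:=e^{-\alpha\ell(A)}\prod_{y\in A\setminus\{z\}}(C_1r_y).
\]
By \eqref{eq:steiner} and \eqref{eq:Kbound}, for $y\in S\setminus A$ we have
\[
q_y\delta_y\,c_{A\cup\{y\}}\geq q\,C_1\,r_y\delta_y\,e^{-\alpha\dist(y,A)}\,c_A\geq K(y,A)\,c_A .
\]
Since $c_{\{z\}}=e^{-\alpha}$, the claim follows from Proposition \ref{prop:key}.
\end{proof}

\section{Large time behaviour}\label{s:ltb}

We treat extinction and survival separately.

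\subsection{Extinction}

We first reduce the problem to an estimate on hitting probabilities.

\begin{lemma}\label{lem:reduction}
Suppose that there are $C,c>0$ and infinitely many $m$ such that
\begin{equation}\label{eq:decay}
\P(0\to z\text{ in }V_m)\leq Ce^{-cm}\qquad\text{for all }z\in\partial V_m .
\end{equation}
Then the set of space-time points reached from $(0,0)$ is almost surely bounded.
\end{lemma}

\begin{proof}
An open path from the origin that leaves $V_m$ first reaches $\partial V_m$ inside $V_m$. By \eqref{eq:decay} and a union bound, the probability of this event tends to $0$ along a sequence of values of $m$. So, almost surely, all open paths from $(0,0)$ stay in some $V_m$. The process restricted to $V_m$ is a finite Markov chain with positive death rates, so it is absorbed at the empty set in finite time.
\end{proof}

By Lemma \ref{lem:boxes}, a hypothesis on the linear density is invariant under translations. To prove extinction under such a hypothesis, it is therefore enough to check \eqref{eq:decay}.

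\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Step 1: choice of the special sites.} Fix $\kappa>0$ such that $\lambda':=\lambda e^{2\kappa}<\lambda_c$, and let $\alpha,C_1$ be given by Proposition \ref{prop:background} for $\lambda'$. We multiply all the rates by $e^\kappa$. This is a change of time, so it affects neither the hitting probabilities nor the ratios $r_y$. By \eqref{hyp:w}, every site with $w_y\leq\kappa$ now has death rate at least $1$ and infection rates at most $\lambda'$. Hence, for $z\in\partial V_m$, Proposition \ref{prop:background} applies with
\[
S:=\{y\in V_m: w_y>\kappa\}\cup\{0,z\}.
\]
By \eqref{hyp:w} we also have $r_y\leq2d\lambda e^{2w_y}$. With $C_2:=\max\{1,2d\lambda C_1\}$, we obtain
\begin{equation}\label{eq:sum}
\P(0\to z\text{ in }V_m)\leq e^\alpha\sum_{\{0,z\}\subset A\subset S}C_2^{\#A}\,e^{2w(A)-\alpha\ell(A)} .
\end{equation}

\emph{Step 2: counting the sets.} Let $C_3:=\sum_{v\in\Z^d}e^{-\alpha|v|/4}\geq1$. Take $A\subset V_m$ with $0\in A$ and $\#A=k$. List its sites $a_1=0,a_2,\dots,a_k$ in the order in which they are first met by a tour, started at $0$, of an animal realising $\ell(A)$. Then $\sum_i|a_{i+1}-a_i|\leq2\ell(A)$, and the increments determine $A$. Consequently,
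\[
\sum_{0\in A\subset V_m,\ \#A=k}e^{-\alpha\ell(A)/2}\leq C_3^{\,k-1},
\]
and so
\begin{equation}\label{eq:entropy}
\sum_{0\in A\subset V_m}(2C_3)^{-\#A}e^{-\alpha\ell(A)/2}\leq1 .
\end{equation}

\emph{Step 3: use of the linear density.} Put $C_4:=2C_2C_3$ and define $\theta$ and $\varepsilon$ by
\[
\theta\Big(2+\frac{\log C_4}{\kappa}\Big)=\frac\alpha4,\qquad\varepsilon:=\frac{\theta}{3(d+1)} .
\]
They depend only on $d$ and $\lambda$. If $\rho(w)<\varepsilon$, then \eqref{eq:goodbox} holds for infinitely many $m$, by Lemma \ref{lem:boxes}. Fix such an $m$, and let $A$ be one of the sets in \eqref{eq:sum}.

Since $A$ contains $0$ and $z$, we have $\ell(A)\geq m$. Applying \eqref{eq:goodbox} to an animal realising $\ell(A)$, and using the definition of $S$, we get
\[
w(A)\leq\theta\,\ell(A),\qquad\#A\leq2+\frac{\theta}{\kappa}\,\ell(A).
\]
Thus $C_4^{\#A}e^{2w(A)}\leq C_4^2\,e^{\alpha\ell(A)/4}$, which gives
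\[
C_2^{\#A}\,e^{2w(A)-\alpha\ell(A)}\leq C_4^2\,e^{-\alpha m/4}\,(2C_3)^{-\#A}e^{-\alpha\ell(A)/2}.
\]
From this, \eqref{eq:sum} and \eqref{eq:entropy}, we conclude that
\[
\P(0\to z\text{ in }V_m)\leq e^\alpha C_4^2\,e^{-\alpha m/4}.
\]
This is \eqref{eq:decay}, and the theorem is proved.
\end{proof}

For Theorem \ref{thm:random} we need a criterion that involves only the ratios \eqref{eq:r}.

\begin{proposition}\label{prop:ratios}
Let $M:=(2de)^2$ and $v_y:=\log\max\{1,Mr_y\}$. If $\rho(v)<1/(3d+3)$, then extinction occurs.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:boxes} with $\theta=1$, there are infinitely many $m$ such that $v(A)\leq\#A$ for every animal $A\subset V_m$ with $\#A\geq m$. Fix such an $m$ and $z\in\partial V_m$. An animal $A\subset V_m$ containing $0$ and $z$ has $n\geq m$ sites. Since $r_y\leq e^{v_y}/M$, it satisfies
\[
\prod_{y\in A\setminus\{z\}}r_y\leq M^{1-n}e^{n}.
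\]
By Corollary \ref{cor:animals},
\[
\P(0\to z\text{ in }V_m)\leq\sum_{n\geq m}(2d)^{2n}M^{1-n}e^n=M\sum_{n\geq m}e^{-n}.
\]
Hence \eqref{eq:decay} holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:random}]
The weight $v_y$ of Proposition \ref{prop:ratios} depends only on $\delta_y$ and on the rates of the edges at $y$. No edge joins two sites of the same parity, so the field $v$ satisfies the hypotheses of Lemma \ref{lem:martin}. If $v_0>t>0$, then one of the $2d$ ratios $\lambda_{0x}/\delta_0$ exceeds $e^t/(2dM)$, and each of them has the law of $R$. Therefore, almost surely,
\begin{equation}\label{eq:J}
\rho(v)\leq c_d\,(2d)^{1/d}J,\qquad\text{where}\quad J:=\int_0^\infty\PP\Big(R>\frac{e^t}{2dM}\Big)^{1/d}dt .
\end{equation}
By Proposition \ref{prop:ratios}, extinction occurs almost surely as soon as $J$ is smaller than a constant depending only on $d$.

1. Markov's inequality gives
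\[
J\leq\EE[\log^\beta(1+R)]^{1/d}\int_0^\infty\Big[\log\Big(1+\frac{e^t}{2dM}\Big)\Big]^{-\beta/d}dt .
\]
The last integral is finite because $\beta>d$. This proves the first statement.

2. Multiplying the infection rates by $a$ replaces $R$ with $aR$, and $J$ with
\[
\int_{-\log(2dMa)}^\infty\PP(\log R>t)^{1/d}\,dt .
\]
By \eqref{hyp:int}, this tends to $0$ as $a\to0$, which proves the second statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dilute}, part 1]
Take $w_y:=\log(1/\delta_y)$, so that \eqref{hyp:w} holds. By Lemma \ref{lem:martin}, almost surely $\rho(w)\leq c_d\,p^{1/d}\log(1/\delta)$. The claim follows from Theorem \ref{thm:main}, with $c:=\varepsilon/(2c_d)$.
\end{proof}

\subsection{Survival}

For an integer $L\geq1$, we partition $\Z^d$ into the cubes $Lk+\{0,\dots,L-1\}^d$, with $k\in\Z^d$. Two cubes are called adjacent if their indices are neighbours.

\begin{proposition}\label{prop:surv}
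Assume that all infection rates equal $\lambda>0$ and that all death rates are at most $1$. There exists $C_*=C_*(d,\lambda)$ with the following property. Suppose that, for some $L\geq1$, there are distinct cubes $(Q_i)_{i\in\Z}$, with $Q_i$ adjacent to $Q_{i+1}$, and sites $x_i\in Q_i$ with $\delta_{x_i}\leq e^{-C_*L}$. Then survival occurs.
\end{proposition}

\begin{proof}
Put $n:=(d+1)L$ and $b:=e^{-2}(1-e^{-\lambda})$. Fix lattice paths with at most $n$ steps that join $x_i$ to $x_{i\pm1}$ inside $Q_i\cup Q_{i\pm1}$. In a time window of length $n$, each of them is crossed by an open path with probability at least $b^n$. Indeed, it is enough that, during the $j$-th unit of time, there is an arrow along the $j$-th edge and no death mark at its endpoints.

Let $N$ be a large integer and $\tau:=Nn\lceil b^{-n}\rceil$. Let $G_{i,j}$ be the event that, during $[j\tau,(j+1)\tau]$, there is no death mark at $x_{i-1}$, $x_i$ or $x_{i+1}$, and both paths leaving $x_i$ are crossed. Then
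\[
\P(G_{i,j})\geq1-2e^{-N}-3\tau e^{-C_*L}.
\]
Since $\tau\leq2N(e/b)^{(d+1)L}$, we can choose $C_*$, depending on $d$, $\lambda$ and $N$, so that this probability is at least $1-3e^{-N}$ for every $L\geq1$.

On $G_{i,j}$, if $x_i$ is occupied at time $j\tau$, then $x_{i-1}$ and $x_{i+1}$ are occupied at time $(j+1)\tau$. Moreover, $G_{i,j}$ is independent of the family of all $G_{i',j'}$ with $j'\neq j$ or $|i'-i|\geq3$. By \cite{lss}, a field with a fixed range of dependence dominates a product measure of density close to $1$ when its marginals are sufficiently close to $1$. So, for $N$ larger than an absolute constant, the events $G_{i,j}$ dominate a supercritical oriented site percolation. The process started from $x_0$ then survives with positive probability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dilute}, part 2]
Fix $N_0$ such that oriented site percolation on $\Z^2$ with density $1-e^{-N_0}$ is supercritical, and take
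\[
L:=\big\lceil(N_0/p)^{1/d}\big\rceil\leq\big(N_0^{1/d}+1\big)p^{-1/d}.
\]
Call a cube good if it contains a site with death rate $\delta$. The cubes are good independently, each with probability at least $1-e^{-N_0}$. Since $d\geq2$, with positive probability two infinite oriented paths of good cubes leave the cube of the origin in opposite quadrants of a coordinate plane. By ergodicity, a doubly infinite self-avoiding path of good cubes exists almost surely.

Choose $C>c$ with $C\geq C_*(N_0^{1/d}+1)$. If $p^{1/d}\log(1/\delta)\geq C$, then $\delta\leq e^{-C_*L}$, and Proposition \ref{prop:surv} gives survival.
\end{proof}

\begin{thebibliography}{99}

\bibitem{akn}
M.~Aizenman, A.~Klein, and C.~M. Newman.
\newblock Percolation methods for disordered quantum Ising models.
\newblock In R.~Koteck\'y, editor, {\em Phase Transitions: Mathematics, Physics, Biology,\dots} World Scientific, 1993.

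\bibitem{andjel}
E.~D. Andjel.
\newblock Survival of multidimensional contact process in random environments.
\newblock {\em Boletim da Sociedade Brasileira de Matem\'atica}, 23:109--119, 1992.

\bibitem{bg}
C.~Bezuidenhout and G.~Grimmett.
\newblock Exponential decay for subcritical contact and percolation processes.
\newblock {\em Annals of Probability}, 19:984--1009, 1991.

\bibitem{bds}
M.~Bramson, R.~Durrett, and R.~H. Schonmann.
\newblock The contact process in a random environment.
\newblock {\em Annals of Probability}, 19:960--983, 1991.

\bibitem{ck}
M.~Campanino and A.~Klein.
\newblock Decay of two-point functions for $(d+1)$-dimensional percolation, Ising and Potts models with $d$-dimensional disorder.
\newblock {\em Communications in Mathematical Physics}, 135:483--497, 1991.

\bibitem{cggk}
J.~T. Cox, A.~Gandolfi, P.~S. Griffin, and H.~Kesten.
\newblock Greedy lattice animals I: upper bounds.
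\newblock {\em Annals of Applied Probability}, 3:1151--1169, 1993.

\bibitem{harris}
T.~E. Harris.
\newblock Contact interactions on a lattice.
\newblock {\em Annals of Probability}, 2:969--988, 1974.

\bibitem{hl}
R.~Holley and T.~M. Liggett.
\newblock The survival of contact processes.
\newblock {\em Annals of Probability}, 6:198--206, 1978.

\bibitem{jung}
P.~Jung.
\newblock The critical value of the contact process with added and removed edges.
\newblock {\em Journal of Theoretical Probability}, 18:949--955, 2005.

\bibitem{klein}
A.~Klein.
\newblock Extinction of contact and percolation processes in a random environment.
\newblock {\em Annals of Probability}, 22:1227--1251, 1994.

\bibitem{liggett91}
T.~M. Liggett.
\newblock Spatially inhomogeneous contact processes.
\newblock In {\em Spatial Stochastic Processes}, pages 105--140. Birkh\"auser, 1991.

\bibitem{liggettbook}
T.~M. Liggett.
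\newblock {\em Stochastic Interacting Systems: Contact, Voter and Exclusion Processes}.
\newblock Springer, 1999.

\bibitem{lss}
T.~M. Liggett, R.~H. Schonmann, and A.~M. Stacey.
\newblock Domination by product measures.
\newblock {\em Annals of Probability}, 25:71--95, 1997.

\bibitem{mss}
N.~Madras, R.~Schinazi, and R.~H. Schonmann.
\newblock On the critical behavior of the contact process in deterministic inhomogeneous environments.
\newblock {\em Annals of Probability}, 22:1140--1159, 1994.

\bibitem{martin}
J.~B. Martin.
\newblock Linear growth for greedy lattice animals.
\newblock {\em Stochastic Processes and their Applications}, 98:43--66, 2002.

\bibitem{ms}
L.~M\'enard and A.~Singh.
\newblock Percolation by cumulative merging and phase transition for the contact process on random graphs.
\newblock {\em Annales Scientifiques de l'\'Ecole Normale Sup\'erieure}, 49:1189--1238, 2016.

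\bibitem{nv}
C.~M. Newman and S.~B. Volchan.
\newblock Persistent survival of one-dimensional contact processes in random environments.
\newblock {\em Annals of Probability}, 24:411--421, 1996.

\bibitem{nw}
C.~M. Newman and C.~C. Wu.
\newblock Percolation and contact processes with low-dimensional inhomogeneity.
\newblock {\em Annals of Probability}, 25:1832--1845, 1997.

\end{thebibliography}

\end{document}
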